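\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zv}{\mathbb{Z}[v^{\pm1}]}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Bdd}{\ddot{\mathcal{B}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sym}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
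\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title{Canonical bases for quantum toroidal algebras, invariant under the extended double affine braid group and the Miki automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a canonical basis for the quantum toroidal algebra of level $(0,0)$ in all simply laced types. It is a basis of the entire algebra, and up to sign it consists of the bar-invariant elements of norm $1+O(v)$ in a certain integral form. We then prove that the extended double affine braid group and the Miki automorphism permute this basis up to sign. The main steps are to show that these symmetries preserve the bilinear form, which is a stable limit of Schur indices, and that they preserve the integral form, including at roots of unity. Along the way we identify the Miki duals of a family of Cartan elements with explicit difference operators of Macdonald type.
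\end{abstract}

\tableofcontents

\section{Introduction}

Canonical bases were discovered by Lusztig and Kashiwara \cite{Lus93,Kas91} for the positive half of a quantum group. Up to sign they are characterised by three conditions: integrality, invariance under a bar involution, and being almost orthonormal. The braid group does not preserve the positive half, so one would like a basis of the whole quantum group which it permutes. Berenstein and Greenstein \cite{BG17} proposed such a basis, and in finite type braid-invariant bases have been obtained by Shen \cite{She22} and by Lu and Pan \cite{LP25}.

Quantum toroidal algebras \cite{GKV95} have a much larger group of symmetries. In type $A$, Miki \cite{Mik99} found an automorphism exchanging the horizontal and vertical quantum affine subalgebras. Laurie \cite{Lau23} constructed an action of the extended double affine braid group $\Bdd$, and used it to obtain a Miki automorphism $\Phi$ in all simply laced types. These symmetries were later enlarged to include the universal cover of $SL_2(\Z)$ \cite{Lau25}. They are defined on generators, and the image of a general element is usually very complicated.

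We know of no earlier canonical basis for a whole quantum toroidal algebra of these types. The closest results appear to be the following. Schiffmann \cite{Sch12} constructed canonical bases for the positive part of the elliptic Hall algebra. Cautis and Williams \cite{CW23} constructed canonical bases for $K$-theoretic Coulomb branches, whose elements model line operators in gauge theory. For affine quivers, the physics of \cite{KMV97} suggests that a duality group built from $\Bdd$ and $SL_2(\Z)$ should permute such line operators.

In this paper we prove a statement of this kind for the quantum toroidal algebra itself. Let $\Ub$ be its quotient of level $(0,0)$, where the central elements $C$ and $k_0^{a_0}\cdots k_n^{a_n}$ equal $1$. This is the only level fixed by all of the symmetries. We work over $\Q(v)$ with $q=v^2$.

\begin{mainthm}
In types $A_n^{(1)}$ $(n\geq2)$, $D_n^{(1)}$ and $E_{6,7,8}^{(1)}$, the algebra $\Ub$ has a $\Zv$-form $\Lambda$, a bar involution and a symmetric bilinear form such that
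\[
\{x\in\Lambda : \overline{x}=x,\ (x,x)\in1+v\Z[[v]]\}=\B\sqcup-\B
\]
for a basis $\B$ of $\Lambda$. The group generated by $\Bdd$, the shift automorphism $X_0$ and the Miki automorphism $\Phi$ preserves all three structures. It therefore permutes $\B\sqcup-\B$.
\end{mainthm}

The basis is indexed by explicit pairs consisting of a charge and a character. It contains the Drinfeld generators, suitably normalised, and the Schur functions in the Cartan currents. Up to sign it therefore contains all of their images under the symmetries.

Our construction combines several known tools. We represent $\Ub$ by the difference operators of \cite{GKLO05,FT19} and let the number of variables tend to infinity, as Schiffmann and Vasserot did for the elliptic Hall algebra \cite{SV11}. The integral form is generated by the monopole operators of \cite{BFN19}. The bilinear form is a limit of the Schur index with line operators \cite{GKL12}, whose interpretation as a twisted trace is developed in \cite{GT24}. The passage from these data to a basis follows Lusztig. None of these structures is visibly compatible with $\Phi$, and most of our work lies in proving that they are. The two substantial results that we take from elsewhere are the symmetries of \cite{Lau23} and an injectivity theorem of Negu\c{t} \cite{Neg22}.

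The paper is arranged as follows. Section~\ref{sec:prelim} recalls the algebra and its symmetries. In Section~\ref{sec:diff} we introduce the difference operators, and obtain the integral form together with a standard basis (Proposition~\ref{prop:standard}). Section~\ref{sec:form} constructs the bilinear form and proves its invariance, by lifting it to all levels, where it has a uniqueness property (Theorem~\ref{thm:form}). The canonical basis is defined in Section~\ref{sec:basis} (Theorem~\ref{thm:basis}). In Section~\ref{sec:inv} we compute the Miki duals of certain monopole operators (Proposition~\ref{prop:dual}) and deduce the invariance of the basis (Theorem~\ref{thm:main}). One technical lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Let $(a_{ij})_{i,j\in I}$ be an affine Cartan matrix of one of the above types, with $I=\{0,\dots,n\}$ and $I_0=I\setminus\{0\}$. Write $i\sim j$ if $a_{ij}=-1$. The root lattice $Q$ has positive cone $Q^+$, bilinear form $(\alpha_i,\alpha_j)=a_{ij}$ and null root $\delta=\sum a_i\alpha_i$, where $a_0=1$ and $\sum_{j\sim i}a_j=2a_i$. We set $\Gamma=Q\oplus\Z\delta'$, with $\delta'$ in the radical of the form.

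The base field is $\kk=\Q(v)$, and $q=v^2$. Let $A(q)$ be the matrix obtained from $(a_{ij})$ by replacing its diagonal entries with $q+q^{-1}$. A \emph{prime} is an irreducible element $\wp$ of $\Zv$, up to units, and a subscript $\wp$ denotes localisation. Note that $q$ is a root of unity modulo $\wp$ exactly when $\wp$ is a cyclotomic polynomial. By Kronecker's theorem, all prime factors of $\det A(q)$ are cyclotomic.

\subsection{Quantum toroidal algebras}

\begin{defn}
The quantum toroidal algebra $\U$ has generators $x^\pm_{i,m}$, $h_{i,r}$, $k_i^{\pm1}$, $C^{\pm1}$ for $i\in I$, $m\in\Z$ and $r\neq0$. Here $C$ is central, the $k_i$ commute with each other and with the $h_{j,r}$, and
\begin{gather*}
k_ix^\pm_{j,m}k_i^{-1}=q^{\pm a_{ij}}x^\pm_{j,m},\qquad
[h_{i,r},h_{j,s}]=\delta_{r+s,0}\frac{[ra_{ij}]}{r}\,\frac{C^r-C^{-r}}{q-q^{-1}},\\
[h_{i,r},x^\pm_{j,m}]=\pm\frac{[ra_{ij}]}{r}C^{\frac{r\mp|r|}{2}}x^\pm_{j,m+r},\qquad
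[x^+_{i,m},x^-_{j,l}]=\delta_{ij}\frac{C^{-l}\phi^+_{i,m+l}-C^{-m}\phi^-_{i,m+l}}{q-q^{-1}},
\end{gather*}
where $\sum_{s\ge0}\phi^\pm_{i,\pm s}z^s=k_i^{\pm1}\exp(\pm(q-q^{-1})\sum_{s>0}h_{i,\pm s}z^s)$. In addition, the $x^+_{i,m}$ satisfy the quadratic and Serre relations of \cite[Definition~4.1]{Lau23} among themselves, as do the $x^-_{i,m}$.
\end{defn}

The algebra is $\Gamma$-graded with $\deg x^\pm_{i,m}=\pm\alpha_i+m\delta'$ and $\deg h_{i,r}=r\delta'$. For $\gamma=\beta+m\delta'$ we put $K_\gamma=k_\beta C^m$. The \emph{horizontal} subalgebra $\U_h$ is generated by all $x^\pm_{i,0}$ and $k_i^{\pm1}$. The \emph{vertical} subalgebra $\U_v$ is generated by $C^{\pm1}$ and the generators with $i\in I_0$.

Define elements $p_{i,r}$ by $r(q-q^{-1})h_{i,r}=\sum_jA_{ij}(q^r)p_{j,r}$. Then
\begin{equation}\label{eq:p}
\begin{aligned}
[p_{i,r},x^\pm_{j,m}]&=\pm\delta_{ij}(q^r-q^{-r})C^{\frac{r\mp|r|}{2}}x^\pm_{j,m+r},\\
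[p_{i,r},p_{j,-r}]&=g_{ij}(r)(C^r-C^{-r}),\qquad g(r)=r(q^{-r}-q^r)A(q^r)^{-1}.
\end{aligned}
\end{equation}

Let $\Ub=\U/(C-1,k_\delta-1)$. It is spanned by $\Ub^-\Ub^0\Ub^+$, where $\Ub^\pm$ is the algebra defined by the $x^\pm_{i,m}$ and the relations among them, and $\Ub^0=\kk[p_{i,r}]\otimes\kk[Q/\Z\delta]$. We view $p_{i,r}$ as the power sums of an alphabet $W_i$. This gives elementary symmetric functions $e_k(W_i)$ and $e_k(W_i^{-1})$ in $\Ub^0$. We normalise the remaining generators by
\[
E_{i,m}=v^{-1}(q-q^{-1})x^+_{i,m},\qquad F_{i,m}=v(q-q^{-1})x^-_{i,m},
\]
and abbreviate $E_i=E_{i,0}$, $F_i=F_{i,0}$.

\subsection{Automorphisms}

There are automorphisms $X_i$ of $\U$ which shift $x^\pm_{j,m}$ to $x^\pm_{j,m\mp\delta_{ij}}$ up to a sign depending on $i,j$, send $k_j$ to $C^{-\delta_{ij}}k_j$, and fix each $h_{j,r}$. Diagram automorphisms $S_\pi$ permute the generators up to sign. The automorphisms $T_i$ of \cite[Proposition~4.10]{Lau23} satisfy $T_i(K_\gamma)=K_{s_i\gamma}$ and, for $j\sim i$,
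\begin{equation}\label{eq:T}
\begin{aligned}
T_i(E_i)&=-q^{-1}F_ik_i, & T_i(E_{j,m})&=\frac{vE_iE_{j,m}-v^{-1}E_{j,m}E_i}{q-q^{-1}},\\
T_i(F_i)&=-qk_i^{-1}E_i, & T_i(F_{j,m})&=-\frac{vF_iF_{j,m}-v^{-1}F_{j,m}F_i}{q-q^{-1}}.
\end{aligned}
\end{equation}
They fix $E_{j,m}$ and $F_{j,m}$ when $a_{ij}=0$, and $T_i^{-1}$ is given by similar formulae with the products reversed. This determines $T_i$, because commutators with $k_j^{\mp1}\phi^\pm_{j,\pm1}$ for $j\sim i$ produce all modes at node $i$ from $E_i$ and $F_i$.

\begin{thm}[{\cite[Theorem~4.11 and Section~5]{Lau23}}]\label{thm:laurie}
The $T_i$, $X_jX_0^{-a_j}$ and $S_\pi$ define an action of $\Bdd$ on $\U$, modified by signs in type $A_{2n}^{(1)}$. Every $x^\pm_{i,m}$ is, up to sign, a $\Bdd$-translate of some $x^\pm_{j,0}$ with $j\in I_0$. Moreover, there is an automorphism $\Phi$ with the following properties.
\begin{enumerate}[label=(\roman*)]
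\item It exchanges $\U_h$ and $\U_v$, and fixes $x^\pm_{j,0}$ and $k_j$ for $j\in I_0$. It acts on degrees by $\delta'\mapsto\delta\mapsto-\delta'$, and $\Phi(C)=k_\delta$, $\Phi(k_\delta)=C^{-1}$.
\item It normalises $\Bdd$ and commutes with $T_j$ for $j\in I_0$. The subgroup generated by the $T_j$ and $X_jX_0^{-a_j}$ for $j\in I_0$, together with its conjugate by $\Phi$, generates $\Bdd$.
\item For $j\in I_0$ and $\varepsilon=\pm1$, the element $\Phi^\varepsilon(x^+_{j,\varepsilon})$ is a linear combination of words of weight $\alpha_j+\delta$ in the $x^+_{i,0}$.
\end{enumerate}
\end{thm}

For (iii), recall from \cite[Corollary~5.3]{Lau23} that this element is the horizontal copy of $x^+_{j,1}$, with products reversed if $\varepsilon=-1$. In the quantum affine algebra, $x^+_{j,1}$ lies in the Drinfeld--Jimbo positive part \cite{Bec94}.

Let $\G$ be the group generated by $\Bdd$, $X_0$ and $\Phi$. It is also generated by $\Phi$, the $X_i$ and the $T_j$ with $j\in I_0$. Each $g\in\G$ acts on degrees by an isometry of $\Gamma$, and $g(K_\gamma)=K_{g\gamma}$. So $\G$ acts on $\Ub$. Its image in the automorphisms of $\Z\delta\oplus\Z\delta'$ is $SL_2(\Z)$.

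\section{Difference operators and the integral form}\label{sec:diff}

In this section we embed $\Ub$ into a product of algebras of difference operators. The leading terms of these operators give a standard basis, and their coefficients give an integral form.

\subsection{The representations}

Fix an orientation of the Dynkin diagram and a positive \emph{even} integer $N$. Let $\mathcal V$ be the set of pairs $a=(i,r)$ with $1\le r\le Na_i$, and put $\alpha_a=\alpha_i$. We write $a\sim b$ or $a\to b$ if the nodes of $a$ and $b$ are so related, and $a\parallel b$ if $a\ne b$ lie at the same node. The group $\Sg$ permutes the indices at each node. A subset of $\mathcal V$ is identified with its indicator vector in $\Z^{\mathcal V}$.

Let $\D_N=\kk(w_a^{1/2}:a\in\mathcal V)\rtimes\Z^{\mathcal V}$, where $D^\mu w_a^{1/2}=q^{\mu_a}w_a^{1/2}D^\mu$. For a function $f(u)$ put $\sym f_\mu=f(q^\mu w)D^\mu$, where $q^\mu w=(q^{\mu_a}w_a)_a$. Then
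\[
\sym f_\mu\sym g_\nu=\sym{f(q^{-\nu}u)g(q^\mu u)}_{\mu+\nu}.
\]
Let $\sh(z)=z^{1/2}-z^{-1/2}$. Set $S(l)=\{l-1,l-3,\dots,1-l\}$ for $l>0$, and $S(l)=\emptyset$ otherwise. With products over ordered pairs, define
\[
t_\mu(u)=\frac{\prod_{a\to b}\ \prod_{m\in S(\mu_b-\mu_a)}\sh(q^mu_a/u_b)}{\prod_{a\parallel b}\ \prod_{m\in S(\mu_b-\mu_a)}\sh(q^{m+1}u_a/u_b)}.
\]
Every $x\in\D_N$ is uniquely a sum $\sum_\mu\sym{x_\mu t_\mu}_\mu$. We call $x_\mu$ its \emph{$\mu$-component}. Components multiply by the rule
\begin{equation}\label{eq:product}
(xy)_\lambda=\sum_{\mu+\nu=\lambda}x_\mu(q^{-\nu}u)\,y_\nu(q^\mu u)\,c_{\mu,\nu}(u).
\end{equation}
Here $c_{\mu,\nu}$ is a product over those pairs $\{a,b\}$ for which $\mu_a-\mu_b$ and $\nu_a-\nu_b$ have opposite signs. Such a pair contributes $\min(|\mu_a-\mu_b|,|\nu_a-\nu_b|)$ factors $\pm\sh(q^mu_a/u_b)$ to the numerator if $a\sim b$, and twice as many to the denominator if $a\parallel b$.

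\begin{prop}[\cite{GKLO05,FT19}]\label{prop:gklo}
There is a homomorphism $\Theta_N:\Ub\to\D_N$ which sends $W_i$ to the alphabet of variables $w_a$ at node $i$, sends $k_\lambda$ to $\prod_aw_a^{(\lambda,\alpha_a)/2}$, and sends
\[
E_{i,m}\mapsto\sum_a\sym{u_a^mt_{-e_a}}_{-e_a},\qquad F_{i,m}\mapsto\sum_a\sym{u_a^mt_{e_a}}_{e_a},
\]
where $a$ runs over node $i$. The series $\sum_s\phi^\pm_{i,s}\zeta^{-s}$ map to the expansions at $\infty$ and $0$ of
\[
\phi_i(\zeta)=\frac{\prod_{j\sim i}\prod_{w\in W_j}\sh(\zeta/w)}{\prod_{w\in W_i}\sh(q\zeta/w)\sh(q^{-1}\zeta/w)}.
\]
\end{prop}

This is a renormalisation of \cite[Theorem~7.1]{FT19}, which applies since each relation involves at most two nodes. To check our constants, note that
\begin{equation}\label{eq:EF}
\sym{t_{\mp e_a}}_{\mp e_a}\sym{t_{\pm e_a}}_{\pm e_a}=\pm(q-q^{-1})\Res_{\zeta=q^{\mp1}w_a}\phi_i(\zeta)\frac{d\zeta}{\zeta},
\end{equation}
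so the relation for $[E_{i,m},F_{i,l}]$ is the residue theorem. We write $x_\mu$ for the components of $\Theta_N(x)$ when $N$ is understood.

Counting the factors of $c_{\mu,\nu}$ shows that for all $x\in\Ub$,
\begin{equation}\label{eq:parity}
x_\mu\in\varpi_\mu\sum_\lambda k_\lambda\,\kk(u),\qquad
\varpi_\mu=\prod_{\{a,b\}:\,a\sim b}(u_au_b)^{(|\mu_a|+|\mu_b|-|\mu_a-\mu_b|)/4}.
\end{equation}
All $\Theta_N(x)$ are $\Sg$-invariant. We order the $\Sg$-orbits in $\Z^{\mathcal V}$ by dominance. The next lemma is a form of the residue conditions in \cite[Section~2]{SS19}.

\begin{lem}\label{lem:poles}
Let $x\in\Ub$. The coefficient of $D^\mu$ in $\Theta_N(x)$ has at most simple poles, lying along the divisors $w_b=q^{2k}w_a$ with $a\parallel b$. The component $x_\mu$ has poles only along the corresponding divisors, and has none along $u_a=u_b$ or where $t_\mu$ has a pole. If $\mu$ is maximal among the orbits with $x_\mu\neq0$, then $x_\mu$ is a Laurent polynomial in the $u_a^{1/2}$.
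\end{lem}

\begin{proof}
By \eqref{eq:product} there are no poles along any other divisors. Since $N$ is even, the generators preserve the ring of symmetric Laurent polynomials with the $\det(W_i)^{1/2}$ adjoined. Hence so does $\Theta_N(x)=\sum f_\nu(w)D^\nu$.

At the generic point of the divisor $w_b=q^{2k}w_a$, the points $q^{2\nu}w$ and $q^{2\mu}w$ are $\Sg$-conjugate only for $\nu=\mu$ and $\nu=\mu':=\mu+(\mu_b-\mu_a+k)(e_a-e_b)$. Apply the Chinese remainder theorem over the local ring of the divisor. If $\mu'=\mu$, it shows that $f_\mu$ is regular. Otherwise it shows that $f_\mu P(q^{2\mu}w)+f_{\mu'}P(q^{2\mu'}w)$ is regular for every symmetric $P$. Taking $P=1$ and $P=p_{i,1}$, we see that $f_\mu$ has at most a simple pole, and none if $f_{\mu'}=0$.

The divisor $u_a=u_b$ belongs to our family only when $\mu_a-\mu_b$ is even. Then either $\mu_a=\mu_b$ and $\mu'=\mu$, or it is a pole of $t_\mu$. Finally, if $\mu$ is maximal and $f_{\mu'}\ne0$, then $\mu'$ lies on the segment from $\mu$ to its image under the transposition $(a\,b)$. The corresponding divisors with $\mu'\ne\mu$ are exactly the poles of $t_\mu$.
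\end{proof}

We shall use two symmetries of $\D_N$. The first is the \emph{bar involution}, which replaces $v$ by $v^{-1}$ in every component. It is an anti-automorphism, being the composite of the anti-automorphism $\sym f_\mu\mapsto\sym{\overline f}_\mu$ with conjugation by the Vandermonde product of the $\sh(w_a/w_b)$.

The second is the $\kk$-linear map $\rho$ given by
\begin{equation}\label{eq:rho}
\rho(x)_{-\mu}=\varsigma_\mu k_{\beta(\mu)}\,x_\mu(u^{-1}),\qquad
\varsigma_\mu=(-1)^{\sum_a\mu_a+\sum_{a\to b}\max(\mu_b-\mu_a,0)},
\end{equation}
where $\beta(\mu)=-\sum\mu_a\alpha_a$. It is a composite of three automorphisms. First invert all $w_a$ and $D^\mu$. Next conjugate by $\prod_{a\to b}\Omega(w_a/w_b)$, where formally $\Omega(qz)/\Omega(q^{-1}z)=\sh(z)$. Lastly multiply the symbol at $-\mu$ by $(-1)^{\sum\mu_a}k_{\beta(\mu)}$.

The bar involution fixes the images of $E_{i,m}$, $F_{i,m}$, $p_{i,r}$ and $k_i$. On the other hand, $\rho$ inverts $k_i$, sends $p_{i,r}$ to $p_{i,-r}$, and satisfies
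\begin{equation}\label{eq:rhogen}
\rho(E_{i,m})=-q^{-1}F_{i,-m}k_i,\qquad \rho(F_{i,m})=-qk_i^{-1}E_{i,-m}.
\end{equation}

\subsection{Monopole operators}

For $\beta=\sum\beta_i\alpha_i\in Q^+$ take alphabets $Z_i$ of size $\beta_i$, and let
\[
\Fc_\beta=\prod_i\det(Z_i)^{(\beta,\alpha_i)/2}\cdot\Zv[Z^{\pm1}]^{\mathrm{sym}}.
\]
For $f\in\Fc_\beta$, the \emph{monopole operators} are
\[
M^\pm_\beta(f)=\sum_J\sym{f(u_J)\,t_{\mp J}}_{\mp J},
\]
where $J\subset\mathcal V$ has $\beta_i$ elements at node $i$. Up to monomial factors these are the dressed minuscule operators of \cite{BFN19,FT19}. Note that
\begin{equation}\label{eq:dress}
[p_{i,r},M^+_\beta(f)]=(q^r-q^{-r})M^+_\beta(f\,p_r(Z_i)).
\end{equation}

Fix $\beta$ and $i$, let $Z'=Z\sqcup\{z\}$ be the variables for $\beta+\alpha_i$, and put
\[
R(\zeta)=\frac{\prod_{j\sim i}\prod_{y\in Z'_j}\sh(\zeta/y)}{\prod_{y\in Z'_i}\sh(q\zeta/y)\sh(q^{-1}\zeta/y)}.
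\]
For $m\in\Z+\frac12(\beta,\alpha_i)$, let $\xi_m$ be the sum of the residues of $\zeta^mR(\zeta)\,d\zeta/\zeta$ away from $0$ and $\infty$. It is the difference of the constant terms of $\zeta^mR$ at $\infty$ and at $0$.

\begin{lem}\label{lem:residue}
Let $g\in\prod_j\det(Z'_j)^{(\beta,\alpha_j)/2}\cdot\Zv[Z'^{\pm1}]^{\mathrm{sym}}$, and write $gz^m=\sum_{l\in\Z}f_l(Z)z^l$. Then $f_l\in\Fc_\beta$, $g\xi_m\in\Fc_{\beta+\alpha_i}$, and
\begin{equation}\label{eq:residue}
\sum_l\frac{q^mM^+_\beta(f_l)E_{i,l}-q^{-m}E_{i,l}M^+_\beta(f_l)}{q-q^{-1}}=\pm M^+_{\beta+\alpha_i}(g\xi_m),
\end{equation}
with a sign independent of $N$. As $i$, $g$ and $m$ vary with $\beta'=\beta+\alpha_i$ fixed, the $g\xi_m$ span $\Fc_{\beta'}$ if $\beta'\notin\Z\delta$. For every $\beta'\neq0$, they span it after localising at any prime that is not cyclotomic.
\end{lem}

\begin{proof}
Consider the terms indexed by $J$ in $M^+_\beta$ and by $a$ in $E_{i,l}$. If $a\in J$ then both factors $c$ in \eqref{eq:product} equal $1$. The two products then give the same value of $g$, multiplied by $q^m(q^{-1}u_a)^m$ and $q^{-m}(qu_a)^m$ respectively, and so they cancel.

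If $a\notin J$ then, with products over $b\in J$ and a sign depending only on $\beta$ and $i$,
\begin{equation}\label{eq:cocycle}
c_{-e_a,-J}=\pm\frac{\prod_{b\sim a}\sh(q^{-1}u_a/u_b)}{\prod_{b\parallel a}\sh(u_a/u_b)\sh(q^{-2}u_a/u_b)},
\end{equation}
and $c_{-J,-e_a}$ is obtained by inverting $q$. So on the left of \eqref{eq:residue} the two products contribute, up to this common sign, $g$ times the residues at $\zeta=qu_a$ and $\zeta=q^{-1}u_a$. Summing over $a$ for fixed $J\cup\{a\}$ proves the identity.

The span of the $g\xi_m$ is a monomial times an ideal of symmetric Laurent polynomials. If $\beta'\notin\Z\delta$, choose $i$ with $(\beta',\alpha_i)>0$. Then $R$ vanishes at $0$ and $\infty$, and the $\xi_m$ which picks out its leading coefficient at $\infty$ is a unit monomial. In general, at a common zero of all the $\xi_m$, the denominator of $R$ divides its numerator for every $i$. Thus for each coordinate $y$ of this point, $qy$ is also a coordinate. This is impossible over a field in which $q$ is not a root of unity.
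\end{proof}

By induction on $\beta$, there is an element of $\Ub^+$ which maps to $M^+_\beta(f)$ for every $N$. Applying \eqref{eq:rho} and \eqref{eq:rhogen} gives the same for $M^-_\beta(f)$ and $\Ub^-$. We use the same names for these elements. Related generation results can be found in \cite{Wee19,JN26}.

\subsection{A standard basis}

A \emph{charge} $\mu$ is a finite multiset of non-zero integers at each node. For large $N$ we pad it with zeros and view it as a dominant vector in $\Z^{\mathcal V}$. Only finitely many charges lie below a given one. Call the variables with $\mu_a=0$ the \emph{bulk}, and let $\widetilde u_i$ be the bulk alphabet at node $i$. Define
\[
R_\mu=\varpi_\mu\cdot\Z[u_a^{\pm1}:\mu_a\ne0]^{\Sg_\mu}\otimes\Z[e_k(\widetilde u_i),e_k(\widetilde u_i^{-1}):i\in I,\ k\geq1]\otimes\Z[Q/\Z\delta],
\]
where the $e_k$ are independent generators and $\Sg_\mu$ is the stabiliser of $\mu$.

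This has a basis $\Xf_\mu$ consisting of the products of $\varpi_\mu$, a Schur Laurent polynomial in each block of equal non-zero $\mu_a$, a universal rational character \cite{Koi89} in each $\widetilde u_i$, and some $k_\lambda$. For large $N$, any finite subset of $\Xf_\mu$ evaluates to distinct irreducible characters of a finite cover of the Levi subgroup $L_\mu\subset\prod GL_{Na_i}$.

For a prime $\wp$, let $\nu_\wp$ be the Gauss valuation on $\kk(w^{1/2})$, extended to $\D_N$ by taking the minimum over coefficients. It is multiplicative, and $\nu_\wp(t_\mu)=0$.

\begin{defn}
The integral form $\Lambda$ is the ring of all $x\in\Ub$ such that $\nu_\wp(\Theta_Nx)\ge0$ for every $\wp$ and $N$.
\end{defn}

We need the following theorem of Negu\c{t} \cite{Neg22}. For a simply laced Cartan matrix, the natural homomorphism from $\Ub^+$ to the shuffle algebra with kernels $(z-q^{-a_{ij}})/(z-1)$ is injective. By \eqref{eq:cocycle}, the image of $x\in\Ub^+$ in this shuffle algebra is, up to a non-zero factor depending only on the weight, its component $x_{-J}$ at a subset $J$. So this component determines $x$. The same holds for $\Ub^-$.

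\begin{prop}\label{prop:standard}
The $\Theta_N$ are jointly injective. For each charge $\mu$ and $\chi\in\Xf_\mu$ there is an element $s_{\mu,\chi}\in\Lambda$ whose $\mu$-component is $\chi$ and whose other components lie at lower charges. These elements form a basis of $\Ub$ over $\kk$, and of $\Lambda$ over $\Zv$. As an algebra, $\Lambda$ is generated by the $M^\pm_\beta(f)$, $e_k(W_i^{\pm1})$ and $k_\lambda$.
\end{prop}

\begin{proof}
Write $\mu=\sum_{c\geq1}J_c-\sum_{c\geq1}J'_c$, where $J_c=\{a:\mu_a\ge c\}$ and $J'_c=\{a:\mu_a\le-c\}$. Multiply operators $M^-$ of the sizes of the $J_c$, then a monomial in the $e_k(W_i^{\pm1})$ and $k_\lambda$, then operators $M^+$ of the sizes of the $J'_c$. The result is supported on charges $\le\mu$. Only the terms indexed by $J_c$ and $J'_c$ contribute to its $\mu$-component, and for these all factors $c$ in \eqref{eq:product} equal $1$. So this component is the product of the chosen symmetric functions, with arguments rescaled by powers of $q$. The sets are nested, so such products span $R_\mu[v^{\pm1}]$. This gives the $s_{\mu,\chi}$, and their images are linearly independent.

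Now write $x\in\Ub$ as a sum of tensors in $\Ub^-_{-\beta}\otimes\Ub^0\otimes\Ub^+_{\beta'}$. Choose $(\beta,\beta')$ maximal such that the tensor is non-zero. Consider the charges whose positive and negative parts have total sizes $\beta$ and $\beta'$. Only this tensor contributes to their components. These components are independent of $N$: they are rational in the variables with $\mu_a\ne0$, and polynomial in the $p_{i,r}$ and $k_\lambda$. By Negu\c{t}'s theorem, the component at the charge with all entries $\pm1$ is non-zero.

A maximal such charge $\mu$ with $x_\mu\ne0$ is maximal among all charges of $x$. Lemma~\ref{lem:poles} and \eqref{eq:parity} therefore give $x_\mu\in\kk\otimes R_\mu$. Subtracting a combination of the $s_{\mu,\chi}$ removes this component, and changes only the tensor of bidegree $(\beta,\beta')$. After finitely many steps we reach zero. This proves spanning and injectivity. If $x\in\Lambda$, then each top component has coefficients in $\Zv$, which gives the remaining statements.
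\end{proof}

\begin{cor}\label{cor:barrho}
The bar involution and $\rho$ are defined on $\Ub$, preserve $\Lambda$, and commute with $\G$.
\end{cor}

\begin{proof}
The first two claims follow from the proposition. Commutation with $X_i$ and $S_\pi$ is clear, and commutation with $T_i$ is checked on the generators in \eqref{eq:T}. For instance, both $\rho T_i$ and $T_i\rho$ send $x^+_{j,m}$ to $(qx^-_{i,0}x^-_{j,-m}-x^-_{j,-m}x^-_{i,0})k_ik_j$ when $j\sim i$. Both maps preserve the subalgebra generated by $E_j,F_j,k_j^{\pm1}$ for $j\in I_0$. Now $\Phi$ fixes this subalgebra pointwise and normalises $\Bdd$, and the $\Bdd$-translates of this subalgebra generate $\Ub$. So both maps commute with $\Phi$.
\end{proof}

\section{An invariant bilinear form}\label{sec:form}

Here we define a form for each $N$ and pass to the limit. We then characterise the limit in a way that is visibly invariant under $\G$.

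\subsection{The Schur index and its limit}

Let $(z)_\infty=\prod_{j\ge0}(1-q^{2j}z)$. With products over ordered pairs, put
\[
\Delta_\mu=(q^2)_\infty^{2|\mathcal V|}\,
\frac{\prod_{a\parallel b}(q^{|\mu_a-\mu_b|}u_a/u_b)_\infty\,(q^{|\mu_a-\mu_b|+2}u_a/u_b)_\infty}{\prod_{a\sim b}(q^{|\mu_a-\mu_b|+1}u_a/u_b)_\infty}.
\]
This is the Weyl density of $L_\mu$, multiplied by a series $\Omega_\mu=1+O(q)$ whose coefficients are integral symmetric functions independent of $N$. By Lemma~\ref{lem:poles}, each $x_\mu$ expands as a Laurent series in $v$ with Laurent polynomial coefficients. Writing $\CT$ for the constant term in $u$, we define
\[
\tr_N(x)=\CT(x_0\Delta_0)/\CT(\Delta_0)\in\Q((v)).
\]

\begin{lem}\label{lem:index}
For all $x,y\in\Ub$,
\[
\tr_N(\rho(x)y)=\frac1{\CT(\Delta_0)}\sum_{\mu\in\Z^{\mathcal V}}\CT\big(x_\mu(u^{-1})\,y_\mu(u)\,\Delta_\mu\big).
\]
Consequently $\tr_N(zy)=\tr_N(\rho^2(y)z)$ for all $y,z\in\Ub$.
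\end{lem}

\begin{proof}
The term of $\Delta_0(w)\cdot(\rho(x)y)_0$ indexed by $\mu$ is
\[
\varsigma_\mu k_{\beta(\mu)}\,x_\mu(u^{-1})y_\mu(u)\cdot t_\mu t_{-\mu}\Delta_0(q^\mu u),\qquad u=q^{-\mu}w.
\]
We compare $t_\mu t_{-\mu}\Delta_0(q^\mu u)$ with $\Delta_\mu$ one pair $\{a,b\}$ at a time. Put $z=u_a/u_b$ and $l=\mu_b-\mu_a$. The ratio is $(-1)^{\max(l,0)}z^{-l/2}$ if $a\to b$, and $(-1)^lz^l$ if $a\parallel b$. Since $N$ is even and $\sum_{j\sim i}a_j=2a_i$, the product of these ratios is $\varsigma_\mu k_{-\beta(\mu)}$. So our term equals $x_\mu(u^{-1})y_\mu(u)\Delta_\mu$.

We must move the $v$-adic torus on which the constant term is taken from $|u|=|q^{-\mu}|$ to $|u|=1$. The term has no poles along $w_b=q^{2k}w_a$ for $a\parallel b$, because $\Delta_0$ has a double zero there and each of the two operators has at most a simple pole. Its other poles are those of $\Delta_\mu$, at $|u_a/u_b|=|q|^{\pm m}$ with $m>|\mu_a-\mu_b|$. The straight path between the two tori avoids them, and the formula follows.

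The formula is symmetric in $x$ and $y$, so $\tr_N(zy)=\tr_N(\rho(y)\rho^{-1}(z))$. Taking $y=1$ gives $\tr_N\circ\rho=\tr_N$, and the last claim follows.
\end{proof}

\begin{lem}\label{lem:stable}
For each $x\in\Ub$ and charge $\mu$ there is a series $x_\mu^\infty\in(\Q\otimes R_\mu)((v))$ which agrees with the $\mu$-component of $\Theta_N(x)$, modulo any given power of $v$, for all large $N$. If $x\in\Lambda$ then $x^\infty_\mu\in R_\mu((v))$.
\end{lem}

The proof is given in Appendix~\ref{app:stable}. Let $\langle\,,\rangle$ be the pairing for which $\Xf_\mu$ is orthonormal. By the Weyl integration formula, $\tr_N(\rho(x)y)$ converges to
\begin{equation}\label{eq:form}
(x,y)=\frac1{\langle1,\Omega_0\rangle}\sum_\mu\langle x^\infty_\mu,\,y^\infty_\mu\Omega_\mu\rangle,
\end{equation}
where the sum is over charges. This is our bilinear form. Setting $\tr(x)=(1,x)$, we have $(x,y)=\tr(\rho(x)y)$.

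\begin{lem}\label{lem:tr}
The functional $\tr$ vanishes in non-zero degrees, and has the following properties. Here $P$ denotes any polynomial in the $p_{i,r}$.
\begin{enumerate}[label=(\roman*)]
\item We have $\tr(1)=1$ and $\tr(zy)=\tr(\rho^2(y)z)$.
\item If $F\in\Ub^-_{-\beta}$ and $E\in\Ub^+_\beta$, then $\tr(PFk_\lambda E)=0$ unless $\lambda-\beta\in\Z\delta$.
\item For $r>0$ we have $\tr(p_{j,-r}Pk_\lambda)=\tr(\partial_{j,r}(P)k_\lambda)$, where $\partial_{j,r}=\sum_ig_{ij}(r)\,\partial/\partial p_{i,r}$.
\end{enumerate}
\end{lem}

\begin{proof}
The statement on degrees and (i) hold for each $\tr_N$. In (ii), we have $PFk_\beta=\rho(x)$ for some $x\in\kk[p]\Ub^+$. The components of $x$ and $E$ depend on the bulk only through power sums, and so does $\Omega_\mu$. If $\lambda-\beta\notin\Z\delta$, then $k_{\lambda-\beta}$ is a non-trivial product of powers of determinants, so the pairing vanishes.

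For (iii) we may take $\lambda=0$. The stable Haar integral satisfies $\langle1,p_{j,-r}P\rangle=r\langle1,\partial P/\partial p_{j,r}\rangle$ \cite{DS94}, while
\[
\Omega_0=\exp\sum_{r>0}\frac1r\sum_{i,j}\Big(\delta_{ij}-\frac{A_{ij}(q^r)}{q^{-r}-q^r}\Big)p_{i,r}p_{j,-r}.
\]
Apply the first identity to $P\Omega_0$ and solve for the left-hand side.
\end{proof}

\subsection{Lifting to all levels}

\begin{thm}\label{thm:form}
The functional $\tr$, and hence the form $(\,,)$, is $\G$-invariant.
\end{thm}

On elements of degree $\gamma$, define $\vartheta(x)=K_\gamma^{-1}xK_\gamma^{-1}$. This is an automorphism of $\U$ which commutes with $\G$, and by \eqref{eq:rhogen} it induces $\rho^2$ on $\Ub$. Our strategy is to exploit the fact that $K_\gamma\neq1$ in $\U$ for every $\gamma\neq0$.

Call a $\Q((v))$-valued functional $d$ \emph{tempered} if, for each $x$, we have $d(K_\gamma x)=0$ for all but finitely many $\gamma\in\Gamma$. Call $y$ \emph{cyclic} for $d$ if $d(zy)=d(\vartheta(y)z)$ for all $z$. The cyclic elements form a subalgebra.

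We also use the algebra $\widetilde\U$ defined without the quadratic and Serre relations. In either algebra, $\U^0$ and $\U^+$ denote the Cartan and positive parts. Let $B^\pm\subset\widetilde\U$ be generated by the $x^\pm_{i,m}$ and the $p_{i,\pm r}$ with $r>0$. The usual straightening argument gives $\widetilde\U\cong B^-\otimes\kk[K_\gamma:\gamma\in\Gamma]\otimes B^+$.

\begin{lem}\label{lem:vanish}
Let $d$ be a tempered functional on $\U$ or $\widetilde\U$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that all $p_{i,-r}$ with $r>0$ are cyclic, and that $d$ vanishes on the subalgebra generated by the $K_\gamma$ and the $p_{i,r}$ with $r>0$. Then $d$ vanishes on $\U^0$.
\item Suppose that all $x^-_{i,m}$ are cyclic, and that $d$ vanishes on $\U^0\U^+$. Then $d=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (b), consider $FK_\eta PE$. Here $F\ne1$ and $E$ are words in the $x^-$ and $x^+$, and $P$ is a monomial in the $p_{i,r}$. Order such elements lexicographically by the length of $F$ and then the length of $P$. Use cyclicity to move $F$ to the right-hand end, and then commute it back to the left. By induction, $d(FK_\eta PE)$ is a non-zero multiple of $d(FK_{\eta+2\gamma}PE)$, where $\gamma=\deg F\ne0$. This holds for every $\eta$, so all of these values vanish by temperedness. For (a), argue in the same way with a non-trivial monomial in the $p_{i,-r}$ in place of $F$.
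\end{proof}

\begin{prop}\label{prop:lift}
There is a unique tempered functional $\tau$ on $\U$ which is supported in degree zero, for which every element is cyclic, and which satisfies $\tau(K_\gamma)=\delta_{\gamma,0}$. Moreover
\[
\tr(x)=\sum_{\gamma\in\Z\delta+\Z\delta'}\tau(K_\gamma x).
\]
\end{prop}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:vanish}. For existence, we first work in $\widetilde\U$. For $y^\pm\in B^\pm$ with $y^+$ homogeneous, say that $y^-K_\eta y^+$ has \emph{excess} $\eta-\deg y^+$. This grades $\widetilde\U$ as a vector space. By Lemma~\ref{lem:tr}(ii),
\begin{equation}\label{eq:excess}
\tr\text{ vanishes on elements whose excess is not in }\Z\delta+\Z\delta'.
\end{equation}
Define $\tau$ to equal $\tr$ in excess $0$ and to vanish in every other excess. It is tempered, it has the stated relation to $\tr$, and each $K_\gamma$ is cyclic.

Let $y=P_-FK_\eta EP_+$, with $P_\pm$ monomials in the $p_{i,\pm r}$ $(r>0)$. Let $f$ be a generator of $B^-$, of degree $-\gamma$. Write $yf=\sum_\kappa(yf)_\kappa$, where $(yf)_\kappa$ has the excess of $y$ plus $2\kappa$. The element $\vartheta(f)y$ has the excess of $y$ plus $2\gamma$, and $\tr(yf)=\tr(\vartheta(f)y)$. So $f$ is cyclic for $\tau$ provided that
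\begin{equation}\label{eq:goal}
\tr((yf)_\kappa)=0\quad\text{for all }\kappa\ne\gamma.
\end{equation}
In straightening $yf$, only three kinds of term change the excess. The commutator of $p_{i,r}$ with $x^-$, and the $C^r$ term of $[p_{i,r},p_{j,-r}]$, each add $r\delta'$ to $\kappa$ when $r>0$. The $\phi^+$ term of $[x^+_{i,m},x^-_{i,l}]$ adds $\alpha_i-l\delta'$.

\emph{The case $f=x^-_{i,l}$.} Put $y_0=P_-FK_\eta E$. Then $y_0f=(y_0f)_0+(y_0f)_\gamma$, and for any polynomial $P$ in the $p_{j,r}$,
\[
\tr((y_0f)_0P)+\tr((y_0f)_\gamma P)=\tr(\vartheta(f)Py_0).
\]
Modulo $\Z\delta+\Z\delta'$, the excess in the first term differs by $2\alpha_i$ from that in the other two. So \eqref{eq:excess} gives
\begin{equation}\label{eq:sep}
\tr((y_0f)_0P)=0.
\end{equation}
In general we have $P_+f=\sum_{s\ge0}C^sx^-_{i,l+s}P_+^{(s)}$ for some polynomials $P_+^{(s)}$. The terms with $\kappa\ne\gamma$ are
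\[
(yf)_{s\delta'}=C^s(y_0x^-_{i,l+s})_0P_+^{(s)},
\]
so \eqref{eq:sep} implies \eqref{eq:goal}.

\emph{The case $f=p_{j,-r}$.} Here $\kappa$ is $0$ or $\gamma=r\delta'$, and $(yf)_\gamma=C^rP_-FK_\eta E\,\partial_{j,r}(P_+)$. It is enough to show that this has the same trace as $p_{j,-r}y$.

The element $(y_0x^-_{i,l})_0$ consists of the term in which $x^-_{i,l}$ passes through $E$, together with terms coming from $\phi^-$. So \eqref{eq:sep} allows us to shorten $F$, at the cost of introducing further $p_{i,-s}$ with $s>0$. By induction there is a polynomial $c$ in these elements and the $k_\lambda$ such that $\tr(PFK_\eta E)=\tr(Pc)$ for all $P$. Lemma~\ref{lem:tr}(iii) now gives
\[
\tr(p_{j,-r}y)=\tr(P_+p_{j,-r}P_-c)=\tr(\partial_{j,r}(P_+)P_-c)=\tr((yf)_\gamma).
\]

\emph{The remaining generators.} For a generator $e$ of $B^+$, consider the tempered functional $d_e(z)=\tau(ze)-\tau(\vartheta(e)z)$. If $f$ and $[e,f]$ are cyclic for $\tau$, then expanding shows that $f$ is cyclic for $d_e$. For $e=p_{i,r}$ with $r>0$, this applies to all generators $f$ of $B^-$. Both parts of Lemma~\ref{lem:vanish} then give $d_e=0$, the required initial vanishing being forced by degrees. Thus $\U^0$ is cyclic. Now part (b) gives $d_e=0$ for $e=x^+_{i,m}$ as well.

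Finally, let $\mathsf r\in B^+$ be one of the omitted relations. By cyclicity, $\tau(z\mathsf rz')$ is a combination of values $\tau(y\mathsf r)$ with $y$ as above. Each $y\mathsf r$ has a single excess, so $\tau(y\mathsf r)$ is either $0$ or $\tr(y\mathsf r)=0$. The relations in $B^-$ are treated likewise, using $\mathsf ry$. Hence $\tau$ descends to $\U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
For $g\in\G$, the functional $\tau\circ g$ has all the defining properties of $\tau$, and so equals $\tau$. Since $g$ permutes the $K_\gamma$ with $\gamma\in\Z\delta+\Z\delta'$, it preserves $\tr$. It also commutes with $\rho$, and therefore preserves the form.
\end{proof}

\section{The canonical basis}\label{sec:basis}

We can now apply Lusztig's method, with the limits of components playing the role of a crystal lattice.

\begin{thm}\label{thm:basis}
For each charge $\mu$ and $\chi\in\Xf_\mu$ there is a unique bar-invariant element $b=b_{\mu,\chi}$ of $\Lambda$ such that
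\[
b^\infty_\nu\in\delta_{\mu\nu}\chi+vR_\nu[[v]]\quad\text{for all charges }\nu.
\]
Its $\mu$-component is $\chi$, and its other components lie at lower charges. These elements form a basis $\B$ of $\Lambda$, with $(b,b')\in\delta_{bb'}+v\Z[[v]]$ for $b,b'\in\B$. Moreover
\begin{equation}\label{eq:char}
\B\sqcup-\B=\{x\in\Lambda:\overline x=x,\ (x,x)\in1+v\Z[[v]]\}.
\end{equation}
\end{thm}

\begin{proof}
Suppose that the elements have been constructed for all charges below $\mu$. By Proposition~\ref{prop:standard} they form a basis for the part of $\Lambda$ supported on those charges. The difference $s_{\mu,\chi}-\overline{s_{\mu,\chi}}$ lies in this part, and its coordinates are anti-invariant under the bar involution. Subtracting from $s_{\mu,\chi}$ their terms of positive degree in $v$ gives a bar-invariant $x\in\Lambda$ with top component $\chi$.

Let $v^{-m}$ be the lowest power of $v$ in the finitely many series $x^\infty_\nu$ with $\nu<\mu$, and suppose that $m\geq0$. By Lemma~\ref{lem:stable}, its coefficient is a finite integral combination of elements of the $\Xf_\nu$. Subtract the same combination of the $b_{\nu,\chi'}$, multiplied by $v^m+v^{-m}$ if $m>0$. This keeps $x$ bar-invariant and decreases $m$. After finitely many steps we obtain $b_{\mu,\chi}$.

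The difference of two solutions has top components with bar-invariant coefficients in $v\Z[v]$, so it is zero. The elements form a basis by triangularity, and they are almost orthonormal by \eqref{eq:form}.

Finally, let $x=\sum c_bb$ lie in the right-hand side of \eqref{eq:char}. If $v^{-m}$ is the lowest power occurring in the $c_b$, then the coefficient of $v^{-2m}$ in $(x,x)$ is a non-zero sum of squares. Thus $m=0$. The $c_b$ are bar-invariant, so they are integers with $\sum c_b^2=1$.
\end{proof}

\begin{eg}
The elements of charge zero are the products of some $k_\lambda$ with universal characters in the $W_i$. A monopole operator $M^\pm_\beta(f)$ lies in $\B$ whenever $f$ is a product of Schur Laurent polynomials and the required powers of determinants. In particular $E_{i,m}$ and $F_{i,m}$ lie in $\B$. By \eqref{eq:EF} we have $(E_iF_i)^\infty_0=(q-q^{-1})k_i$, and it follows that the Casimir element $E_iF_i+q^{-1}k_i+qk_i^{-1}$ lies in $\B$. So $\B$ behaves like a \emph{dual} canonical basis.
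\end{eg}

\section{Invariance of the canonical basis}\label{sec:inv}

We come to our main result.

\begin{thm}\label{thm:main}
The group $\G$ preserves $\Lambda$ and permutes $\B\sqcup-\B$.
\end{thm}

In view of \eqref{eq:char}, Corollary~\ref{cor:barrho} and Theorem~\ref{thm:form}, what remains is the invariance of $\Lambda$. Away from roots of unity, $\Lambda$ is generated by $q$-commutators of the Drinfeld generators. At roots of unity further generators are needed, and we must understand their images under $\Phi$.

\subsection{Divided commutators}

Let $\overline Q=Q/\Z\delta$. Grade $\Ub$ by $\overline Q\times\overline Q/2\overline Q$, giving $E_{i,m}$, $F_{i,m}$, $k_\lambda$ and $p_{i,r}$ the degrees $(\alpha_i,0)$, $(-\alpha_i,\alpha_i)$, $(0,\lambda)$ and $(0,0)$. For $x$ and $y$ of degrees $(\beta,\lambda)$ and $(\beta',\lambda')$, a \emph{divided commutator} is an element
\[
\frac{xy-q^eyx}{q-q^{-1}}\qquad\text{with }e\equiv(\beta,\beta')+(\beta,\lambda')+(\lambda,\beta')\pmod 2.
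\]
By \eqref{eq:T}, $\Bdd$ acts on these degrees diagonally through isometries. Theorem~\ref{thm:laurie} then shows that $\Phi$ preserves them. So $\G$ respects divided commutators. Let $\Pc$ be the smallest $\Zv$-subalgebra which contains all $E_{i,m}$, $F_{i,m}$, $k_\lambda$ and is closed under divided commutators. It contains every $\phi^\pm_{i,s}$.

\begin{lem}\label{lem:P}
The ring $\Lambda$ is closed under divided commutators, so $\Pc\subset\Lambda$. The ring $\Pc$ is $\G$-stable, and $\Pc_\wp=\Lambda_\wp$ whenever $\wp$ is not cyclotomic.
\end{lem}

\begin{proof}
Let $d_i=\det(W_i)^{1/2}\prod_{i\to j}\det(W_j)^{1/2}$. As $N$ is even, the coefficients of $E_{i,m}$ and $F_{i,m}$ lie in $d_i\kk(w)$ and $d_ik_i\kk(w)$. Hence the coefficients of an element of weight $\beta\in Q$ and second degree $\lambda$ lie in $\prod d_i^{\beta_i}k_\lambda\kk(w)$. Modulo $q^2-1$, the integral functions in $\kk(w)$ commute with every $D^\mu$. Moving the square roots past the shifts produces exactly the sign $q^e$. This proves the first claim.

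Fix $i$. The elements $E_i$, $F_i$, $k_\lambda$ and the $E_{j,m}$, $F_{j,m}$ with $j\ne i$ already generate $\Pc$ under its operations. Indeed, for $j\sim i$ the divided commutator with $k_j^{\mp1}\phi^\pm_{j,\pm1}$ shifts modes at node $i$, up to sign. So \eqref{eq:T} shows that $T_i^{\pm1}$ preserves $\Pc$. The same is clear for $X_i^{\pm1}$ and $S_\pi$. It holds for $\Phi^{\pm1}$ because these send each $E_{i,m}$ and $F_{i,m}$ to a $\Bdd$-translate of a generator, up to sign.

Suppose that $\wp$ is not cyclotomic. By Lemma~\ref{lem:residue} and induction, $\Pc_\wp$ contains all $M^+_\beta(f)$. Consider the graded endomorphism of $\Zv[e_k(W_i):i,k]$ which sends $(-1)^ke_k(W_i)$ to $k_i^{-1}\phi^+_{i,k}$. It acts on power sums by $-A(q^r)$. So its determinant in each degree is a product of factors $\det A(q^r)$ up to sign, which is a unit at $\wp$. Hence $e_k(W_i)\in\Pc_\wp$. Since $\rho$ preserves $\Pc$, the other generators of $\Lambda$ lie in $\Pc_\wp$ too.
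\end{proof}

\subsection{Miki duals of monopole operators}

Let $M_k=M^+_{k\delta}(1)$. This is the operator $\sum_J\sym{t_{-J}}_{-J}$, summed over the subsets $J$ with $ka_i$ elements at node $i$. It is an analogue of the $k$-th Macdonald operator. In type $A$, related commuting elements of the shuffle algebra are studied in \cite{FT16}.

\begin{lem}\label{lem:central}
The centraliser of $\U_v$ in $\Ub$ is $\kk[p_{0,r}:r\neq0]$, and each $T_j$ with $j\in I_0$ fixes it pointwise. The centraliser of $\U_h$ contains every $M_k$.
\end{lem}

\begin{proof}
Every node is adjacent to a node $j\in I_0$, and the zeros of $\phi_j(\zeta)$ are the variables adjacent to $j$. So an element commuting with $\U_v$ has no components with $\mu\ne0$, and lies in $\Ub^0$. As it commutes with each $E_j$, it depends only on $W_0$. The converse is \eqref{eq:p}. In particular the centre of $\Ub$ is $\kk$. By \eqref{eq:T}, $T_j$ commutes with $\operatorname{ad}p_{0,r}$. Thus $T_j(p_{0,r})-p_{0,r}$ is central of degree $r\delta'$, and so is zero.

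Apply Lemma~\ref{lem:residue} with $\beta=k\delta$, $g=1$ and $m=0$. Here $R$ vanishes at $0$ and $\infty$, so $M_k$ commutes with $E_i$. Applying $\rho$, we find that $M^-_{l\delta}(1)$ commutes with $F_i$ for all $l$. In $\D_N$ we have $M_kD^{\mathcal V}=M^-_{(N-k)\delta}(1)$, and $D^{\mathcal V}$ commutes with $F_i$. So $M_k$ commutes with $F_i$. It clearly commutes with $k_i$.
\end{proof}

\begin{prop}\label{prop:dual}
For $\varepsilon=\pm1$ and $k\ge0$ we have $\Phi^\varepsilon(M_k)=c_k\,e_k(W_0^{-\varepsilon})$ for some $c_k\in\pm v^{\Z}$.
\end{prop}

\begin{proof}
Fix $j\in I_0$, and put $Y=E_{j,\varepsilon}$ and $\mathsf q=q^{2\varepsilon}$. Let $g_0=\prod_i\det(Z_i)^{\varepsilon a_{ij}/2}$. Lemma~\ref{lem:residue} with $\beta=k\delta$, $g=1$ and $m=\varepsilon$ gives
\begin{equation}\label{eq:MY}
\mathsf qM_kY-YM_k=\pm q^\varepsilon(q-q^{-1})M^+_{k\delta+\alpha_j}(g_0).
\end{equation}
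Apply it again with $\beta=k\delta+\alpha_j$, $g=g_0$ and $m=0$. Now $\xi_0=0$, so the right-hand side of \eqref{eq:MY} commutes with $Y$. That is,
\begin{equation}\label{eq:serre}
Y^2M_k-(1+\mathsf q)YM_kY+\mathsf qM_kY^2=0.
\end{equation}

By Lemma~\ref{lem:central}, $f=\Phi^\varepsilon(M_k)$ is a polynomial in the $p_{0,r}$, and it has degree $-\varepsilon k\delta'$. By Theorem~\ref{thm:laurie}(iii), each word in $y=\Phi^\varepsilon(Y)$ contains exactly one generator from node $0$, namely $E_0$. So in $\D_N$ we have $y=\sum_ay_a$, where $a$ runs over node $0$ and $y_a$ has shift $-e_a$ at that node. For large $N$, all $y_a$ are non-zero by symmetry.

Let $\sigma_a$ multiply $w_a$ by $q^{-2}$. Apply $\Phi^\varepsilon$ to \eqref{eq:serre} and take the part with shift $-2e_a$ at node $0$. We obtain
\[
\big((\sigma_a-1)(\sigma_a-\mathsf q)f\big)\,y_a^2=0.
\]
Thus $f$ is a polynomial of degree at most one in each $z_a=w_a^{-\varepsilon}$. It is symmetric and homogeneous of degree $k$, so $f=c_ke_k(z)$ with $c_k\in\kk^\times$ and $c_0=1$.

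It remains to show that $c_k$ is a unit. Put $y'=\sum z_ay_a$ and $y''=\sum z_a^{-1}y_a$. Up to signs and powers of $q$, these are the images of the elements $X_0^{\pm1}(y)\in\Pc$. Write $e_k=e_k(z)$. Both $[y_a,e_k]$ and $z_a(\mathsf qe_{k-1}y_a-y_ae_{k-1})$ equal $(\mathsf q-1)z_ae_{k-1}(z\setminus z_a)y_a$. Therefore
\[
[y,e_k]=\mathsf qe_{k-1}y'-y'e_{k-1},\qquad [y'',e_k]=\mathsf qe_{k-1}y-ye_{k-1}.
\]
Applying $\Phi^{-\varepsilon}$, we obtain $Y',Y''\in\Pc$ such that
\begin{align*}
c_{k-1}[Y,M_k]&=c_k(\mathsf qM_{k-1}Y'-Y'M_{k-1}),\\
c_{k-1}[Y'',M_k]&=c_k(\mathsf qM_{k-1}Y-YM_{k-1}).
\end{align*}
By Lemma~\ref{lem:P}, all four brackets lie in $(q-q^{-1})\Lambda$. After division by $q-q^{-1}$, the last one is not divisible by any prime, by \eqref{eq:MY}. Neither is the first. Indeed, by \eqref{eq:MY} its components with an entry $-2$ are those of $(\mathsf q-1)M_kY$, and these are monomials times $\mathsf q-1$. So $c_k/c_{k-1}$ and its inverse both lie in $\Zv$.
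\end{proof}

\subsection{Integrality at roots of unity}

One more lemma is needed before we prove the theorem.

\begin{lem}\label{lem:modp}
Let $\wp$ be cyclotomic with $q^2\not\equiv1$. Suppose that $z\in\Lambda_\wp$ commutes with $\Pc$ modulo $\wp$. Then $z$ is central in $\Lambda_\wp/\wp$. If moreover $z\not\equiv0$ has degree $r\delta$ or $r\delta'$, then $q^{2r}\equiv1$.
\end{lem}

\begin{proof}
Work in the reduction of $\D_N$ modulo $\wp$, for large $N$. Since $z$ commutes with each $\phi_i(\zeta)$, every shift $\mu$ occurring in $z$ fixes its zeros. So $q^{2\mu_a}\equiv1$ for all $a$, and $z$ commutes with every rational function of the $w_a$. It commutes with all $E_{i,m}$ and $F_{i,m}$. By a Vandermonde argument it therefore commutes with each $\sym{t_{\pm e_a}}_{\pm e_a}$. By \eqref{eq:parity}, these elements, the rational functions and the $k_\lambda$ generate an algebra containing the image of $\Lambda_\wp$. So $z$ is central.

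In particular $z$ commutes with $\det(W_0)=e_N(W_0)$ and with $D^{\mathcal V}=M^-_{N\delta}(1)$. In degree $r\delta$ the first of these commutes with $z$ up to a factor $q^{\pm2r}$, and in degree $r\delta'$ the second does.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove that $g(\Lambda)\subset\Lambda$ when $g$ is one of the generators $X_i$, $\Phi$ or $T_j$ $(j\in I_0)$ of $\G$. For then $g(\B)\subset\B\sqcup-\B$ by \eqref{eq:char}. Since $g(\B)$ is a basis of $\Ub$, it follows that $g$ permutes $\B\sqcup-\B$ and that $g(\Lambda)=\Lambda$.

The automorphism $X_i$ multiplies each component by a signed monomial, and so preserves $\Lambda$. Let $g$ be $\Phi$ or $T_j$. As $\Lambda$ is free over $\Zv$, we may work one prime $\wp$ at a time. By Lemma~\ref{lem:P} we may assume that $\wp$ is cyclotomic, so that $\Zv_\wp$ contains $\Q$. Since $g$ commutes with $\rho$, it is enough to show that $g(p_{i,r})$ and $g(M^+_\beta(f))$ lie in $\Lambda_\wp$.

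\emph{Step 1: $g(M_k)$ and $g(p_{0,r})$ lie in $\Lambda_\wp$.} For $g=\Phi$ this follows from the two cases of Proposition~\ref{prop:dual}, using $\rho$ for negative $r$. The automorphism $T_j$ fixes $p_{0,r}$ by Lemma~\ref{lem:central}. It commutes with $\Phi$, so it also fixes $M_k$.

\emph{Step 2: every $g(p_{i,r})$ lies in $\Lambda_\wp$.} First suppose that $q^{2r}\equiv1$. Then the $I_0\times I_0$ block of $A(q^r)$ is invertible modulo $\wp$. So $p_{i,r}$ is a $\Zv_\wp$-combination of $p_{0,r}$ and the elements $(q-q^{-1})h_{l,r}\in\Pc_\wp$, and we are done.

Now suppose that $q^{2r}\not\equiv1$ and $g(p_{i,r})\notin\Lambda_\wp$. Choose $s>0$ such that $z=\wp^sg(p_{i,r})$ lies in $\Lambda_\wp$ and is non-zero modulo $\wp$. By \eqref{eq:p}, $z$ commutes modulo $\wp$ with the images under $g$ of all $E_{l,m}$, $F_{l,m}$ and $k_\lambda$. These generate $\Pc_\wp$ as an algebra, because $q-q^{-1}$ is a unit. But $z$ has degree $r\delta$ or $r\delta'$, which contradicts Lemma~\ref{lem:modp}.

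\emph{Step 3: the operator $(q^r-q^{-r})^{-1}\operatorname{ad}g(p_{i,r})$ preserves $\Lambda_\wp$.} This is clear if $q^{2r}\not\equiv1$. If $q^2\equiv1$, then $[r]$ is a unit and the claim follows from Lemma~\ref{lem:P}. In the remaining case, $\wp$ divides $q^r-q^{-r}$ exactly once. By \eqref{eq:p}, $g(p_{i,r})$ commutes with $\Pc$ modulo $\wp$, and Lemma~\ref{lem:modp} applies.

\emph{Step 4: every $g(M^+_\beta(f))$ lies in $\Lambda_\wp$.} We use induction on $\beta$. If $\beta\notin\Z\delta$, then Lemma~\ref{lem:residue} expresses $M^+_\beta(f)$ through divided commutators of lower monopole operators with the $E_{i,l}$. The claim then follows from Lemma~\ref{lem:P}. If $\beta=k\delta$, then $f$ is a polynomial over $\Zv_\wp$ in the power sums $p_r(Z_i)$, $r\neq0$. By \eqref{eq:dress}, $g(M^+_\beta(f))$ is obtained from $g(M_k)$ by the operators of Step 3. This completes the proof.
\end{proof}

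\begin{cor}
For $\varepsilon=\pm1$ we have $\Phi^\varepsilon(M_k)=\pm e_k(W_0^{-\varepsilon})$. The ring $\Lambda/(v-1)$ is a commutative Poisson algebra, on which $\G$ acts by Poisson automorphisms that permute a basis up to sign.
\end{cor}

\begin{proof}
Both $M_k$ and $e_k(W_0^{-\varepsilon})$ lie in $\B$, so $c_k=\pm1$. The rest follows from Lemma~\ref{lem:P} and Theorem~\ref{thm:main}.
\end{proof}

We end with some questions that our methods leave open. The structure constants of $\B$ lie in $\Zv$, but we have not shown that the signs can be chosen to make them positive. We expect that for large $N$ the map $\Theta_N$ sends a given element of $\B$ to the class of a simple object in the category of \cite{CW23}, up to normalisation. This would be a natural route to positivity. It would also be interesting to treat the non-simply laced types, and to lift $\B$ to all levels. Proposition~\ref{prop:lift} already provides an invariant trace for the latter problem.

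\appendix
\section{Proof of Lemma~\ref{lem:stable}}\label{app:stable}

Let $S$ be a finite set of indices and $\mathbf s\in\mathbb R^S$. In this appendix, the bulk consists of the indices outside $S$. Let $|\cdot|_{\mathbf s}$ be the Gauss norm on $\kk(u^{1/2})$ which extends the $v$-adic absolute value, with $|u_a|=|q|^{s_a}$ for $a\in S$ and $|u_b|=1$ on the bulk.

By a \emph{test polynomial} we mean a polynomial over $\kk$ in the $u_a^{\pm1/2}$ for $a\in S$, the power sums of the bulk alphabets, and the restrictions of the $k_\lambda$ to the bulk. A sequence of functions $(f_N)$ is \emph{$\mathbf s$-stable} if for each $\epsilon>0$ there is a single test polynomial $P$ with $|f_N-P|_{\mathbf s}<\epsilon$ for all large $N$. Sums and products of $\mathbf s$-stable sequences are $\mathbf s$-stable. Call $\mathbf s$ \emph{generic} if no $s_a$ and no $s_a-s_b$ with $a\neq b$ is an integer.

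\medskip\noindent\emph{Step 1: passing to non-generic radii.} Suppose that $(f_N)$ is stable for all generic radii. Suppose also that its denominators are products of binomials $1-q^mu_a/u_b$ with $|q^mu_a/u_b|_{\mathbf s}\ne1$. We claim that it is $\mathbf s$-stable.

On a neighbourhood of $\mathbf s$ independent of $N$, each $f_N$ has a single Laurent expansion in the variables of $S$. Choose generic points $\mathbf s^1,\dots,\mathbf s^l$ of this neighbourhood whose convex hull contains $\mathbf s$, together with $\epsilon$-approximations $P^1,\dots,P^l$ at these points. For each monomial $u^{\mathbf m}$ in the variables of $S$, there is some $j$ with $|u^{\mathbf m}|_{\mathbf s}\le|u^{\mathbf m}|_{\mathbf s^j}$. Take the coefficient of $u^{\mathbf m}$ from $P^j$. The resulting test polynomial is an $\epsilon$-approximation at $\mathbf s$.

\medskip\noindent\emph{Step 2: generic radii.} We show that $x_\mu$ is $\mathbf s$-stable whenever $S$ contains the support of $\mu$ and $\mathbf s$ is generic. We argue by induction on the length of a word $x$ in the generators. Multiplication by an element of $\Ub^0$ causes no difficulty, and the cases of $E_{i,m}$ and $F_{i,m}$ are symmetric. By \eqref{eq:product},
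\[
(xE_{i,m})_\mu=\sum_ax_{\mu+e_a}(q^{e_a}u)\,(q^{\mu_a+1}u_a)^m\,c_{\mu+e_a,-e_a},
\]
where $a$ runs over node $i$. The factors of $c_{\mu+e_a,-e_a}$ that pair $a$ with an index of $S$ are stable, since $\mathbf s$ is generic. Other bulk indices occur only if $\mu_a\ge0$. They then contribute, with a sign independent of $N$,
\begin{equation}\label{eq:bulk}
\pm\frac{\prod_{b\sim a}\sh(\zeta/u_b)}{\prod_{b\parallel a}\sh(q\zeta/u_b)\sh(q^{-1}\zeta/u_b)},\qquad\zeta=q^{\mu_a+1}u_a,
\end{equation}
where $b$ runs over the bulk.

Suppose first that $a\in S$. The factor $x_{\mu+e_a}(q^{e_a}u)$ is stable by induction. Write $|\zeta|=|q|^s$, so that $s\notin\Z$. If $|s|>1$, we expand \eqref{eq:bulk} at $\zeta=0$ or $\infty$. The powers of $\zeta$ and $q$ in its leading term are independent of $N$, because $\sum_{j\sim i}a_j=2a_i$, so it is stable. If $|s|<1$, its norm is $|q|^{(1-|s|)Na_i+O(1)}$, which tends to zero.

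Now suppose that $a$ is in the bulk, so that $\zeta=qu_a$. We need $x_{\mu+e_a}$ on $S\cup\{a\}$ at the radii $(\mathbf s,1)$. The only binomials that could violate the hypothesis of Step 1 are $1-u_b/u_{b'}$ and $1-qu_b/u_a$, for other bulk indices $b,b'$. The second is a pole of $t_{\mu+e_a}$, so both are excluded by Lemma~\ref{lem:poles}. Thus this factor is stable.

The expression \eqref{eq:bulk} is a stable sequence times $\prod_{b\parallel a}(1-u_a/u_b)^{-1}$, and this product has norm $1$. So up to an arbitrarily small error, the sum over bulk indices $a$ is a finite combination, with test polynomials as coefficients, of the sums
\[
\sum_au_a^l\prod_{b\parallel a}(1-u_a/u_b)^{-1}.
\]
By \eqref{eq:parity} we may discard the terms with $l\notin\Z$. Each remaining sum is the complete symmetric function of degree $-l$ in the inverse bulk variables if $l\le0$. If $l>0$, it is zero for large $N$. This completes the induction.

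\medskip\noindent\emph{Step 3: conclusion.} Take $S$ to be the support of $\mu$. By Lemma~\ref{lem:poles} and Step 1, $x_\mu$ is $\mathbf 0$-stable. We may average each approximation over $\Sg_\mu$, and discard its monomials that are incompatible with \eqref{eq:parity}, without increasing the error. The approximations then lie in $\kk\otimes R_\mu$. A non-zero element of $\Q\otimes R_\mu$ is non-zero for large $N$, so they converge to a series $x^\infty_\mu$.

If $x\in\Lambda$, then $x_\mu$ is a Laurent polynomial over $\Zv$ divided by binomials $1-q^mu_a/u_b$ with $m>0$. Its expansion has integer coefficients. Each coefficient of $x^\infty_\mu$ is therefore an integral combination of irreducible characters for large $N$, and so lies in $R_\mu$. \qed

\end{document}
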